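\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\res}{\mathrm{res}}
\newcommand{\low}{\mathrm{low}}

\title{Acoustic streaming and Rayleigh's slip law for the compressible Navier-Stokes system with Dirichlet boundary conditions}
\author{Claude}
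\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we justify the theory of acoustic streaming for the barotropic compressible Navier-Stokes system in a smooth bounded domain of $\mathbb R^3$ with no-slip walls. An oscillating potential force, off resonance or at a simple resonance, sustains a sound wave of frequency $1/\ep$ and velocity of order $\ep^{-1/2}$. We prove that the strong solution exists on a time interval independent of the Mach number $\ep$, and that its average over one period converges to the solution of a nonlinear system of Navier-Stokes type. The limit does not vanish on the wall: it takes the slip velocity predicted by Rayleigh and Nyborg. Apart from spectral conditions on the frequency, we only assume an explicit bound on the Reynolds number of the oscillating boundary layer. The proof combines an approximate solution of arbitrary order with a stability estimate based on the wave action.
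\end{abstract}

\maketitle

\section{Introduction and backgrounds}

This paper concerns the mean flow which a sound wave generates in a viscous gas enclosed in a rigid container. The gas obeys the scaled compressible Navier-Stokes system
\begin{equation}\label{CNS}
\left\{\begin{aligned}
&\p_t\rho^\ep+\div(\rho^\ep u^\ep)=0,\\
&\rho^\ep(\p_tu^\ep+u^\ep\cdot\na u^\ep)+\frac{\na P(\rho^\ep)}{\ep^2}-Lu^\ep
=\rho^\ep\Big(f+\ep^{\frac\iota2-2}\,\na G\big(t,\tfrac t\ep,x\big)\Big),\\
&u^\ep|_{\Gamma}=0,\qquad (\rho^\ep,u^\ep)=(1,0)\ \text{ for }t\le0 ,
\end{aligned}\right.
\end{equation}
in a smooth bounded connected domain $\Omega\subset\mathbb R^3$ with boundary $\Gamma$. The pressure law $P$ is smooth, with $P'(1)=1$, and
\[
L=\mu\Delta+\mu'\na\div,\qquad \mu>0,\quad\mu'\ge\mu/3,\quad \nu:=\mu+\mu'.
\]
The sound is produced by the potential $G(t,\theta,x)=\Re(ie^{i\theta}g(t,x))$. For instance, a container shaken along an axis corresponds, in its own frame, to a function $g$ which is linear in $x$. The complex function $g$ and the real force $f(t,x)$ are smooth on $\mathbb R\times\overline\Omega$ and vanish for $t\le0$. The case $f=0$ is the classical one. The exponent is $\iota=1$ off resonance and $\iota=2$ at resonance.

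The scaling is best read in the acoustic variables $\de=\sqrt\ep$, $s=t/\ep$, $v=\ep u^\ep$. With $h(\rho)=\int_1^\rho P'(r)\,dr/r$, the system becomes
\begin{equation}\label{CNSa}
\left\{\begin{aligned}
&\p_s\rho+\div(\rho v)=0,\\
&\p_sv+\na\big(h(\rho)+\tfrac12|v|^2\big)+\curl v\times v-\frac{\de^2}{\rho}Lv=\de^\iota\na G+\de^4f .
\end{aligned}\right.
\end{equation}
The wave has frequency $1$ and amplitude $\de$, and its boundary layer has width $\de$. We follow it for a number of periods of order $\de^{-2}$. This is the regime in which inertia and viscosity act on the mean flow with comparable strength.

Let us first recall the formal theory. To explain the circulation of air in Kundt's tube, Rayleigh \cite{Ray} computed in 1884 the mean of the quadratic terms in the oscillating boundary layer. A wave with tangential velocity $V(x)\cos\omega t$ acts on the interior fluid as if the wall were sliding with the velocity
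\[
-\frac{3}{4\omega}\,V\,V',
\]
whatever the viscosity. This law was extended to general waves and walls by Nyborg \cite{Nyb}; see \cite{VB,BB} for its modern form. Eckart \cite{Eck} identified the mean force due to absorption in the interior, Stuart \cite{Stu} and Lighthill \cite{Lig} stressed the role of the inertia of the mean flow, and Craik and Leibovich \cite{CL} found the vortex force exerted by a wave with a Stokes drift. We refer to \cite{Ril} for a review. These derivations are formal expansions, and the resulting equations are the usual starting point for computations, see for instance \cite{Kos}.

We now turn to rigorous results. For bounded ill-prepared data, the low Mach number limit of weak solutions is due to Lions and Masmoudi \cite{LM}. Desjardins, Grenier, Lions and Masmoudi \cite{DGLM} showed that the oscillating layer at a no-slip wall damps the acoustic waves, and this linear layer was analysed further in \cite{JM,STJ}. Strong solutions with ill-prepared data were treated under slip conditions in \cite{MRS} and, with stratification, in \cite{OW}. Gu, Jiang, Ju and Ou \cite{GJJO} recently treated the full system with no-slip walls and well-prepared data. Time-periodic solutions at a fixed Mach number and for small forces go back to Valli \cite{Val}. For incompressible convection under rapidly oscillating forces, averaging was justified by Simonenko \cite{Sim}.

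The closest work, from which we take our scheme, is that of Masmoudi, Sun, Wang and Zhang \cite{MSWZ} on a strip with no-slip walls and vanishing vertical viscosity. They separate the acoustic wave from the mean flow, attach an oscillating boundary layer to the wave, and let the normal flux of this layer act back on the wave as a damping term. They then prove that the remainder is stable.

In these low Mach number results the velocity stays bounded in $L^2$. Rayleigh's slip is then formally of order $\ep$ and cannot be seen in the limit. To our knowledge, neither the slip law nor the equations of streaming have been derived rigorously from the nonlinear compressible system. \textit{Our goal is to give such a derivation, in a general domain and for a wave strong enough to drive a mean flow of order one.} Two things have to be done:

(1) to construct an approximate solution which includes the interaction of the oscillating layer with itself;

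(2) to prove that a wave of size $\ep^{-1/2}$ is stable for times $t$ of order one.

The second point is the main one. The energy method gives a growth $\exp(Ct/\sqrt\ep)$, which no approximate solution of finite order can compensate. It is not clear how to remove the terms responsible by a normal form, since the acoustic spectrum becomes dense at high frequency and the wave can carry a perturbation from one eigenfrequency to another. Such a transfer changes the energy, but it preserves the \emph{wave action}, that is, the energy divided by the frequency. This is the principle behind the Manley-Rowe relations \cite{MR}. We turn it into an estimate by means of a Fourier multiplier \emph{in time}, which commutes with the viscous term and respects the no-slip condition.

\subsection{Approximate solution}

Let $0=\lambda_0^2<\lambda_1^2\le\lambda_2^2\le\dots$, with $\lambda_j\geq 0$, be the Neumann eigenvalues of $-\Delta$ in $\Omega$. We assume throughout that
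\begin{equation}\label{NR}
\lambda_j\notin\{2,3,4,\dots\}\quad\text{and}\quad\lambda_j\pm\lambda_k\ne1\qquad\text{for all }j,k\ge1 .
\end{equation}
Let $d(x)$ be the distance to $\Gamma$ and $N$ the inward normal. Near $\Gamma$ we write $x=y+dN(y)$ with $y\in\Gamma$. We set
\[
\beta=(2\mu)^{-1/2},\qquad\kappa=(1+i)\beta ,
\]
and define the acoustic potential $\phi(t,x)$ in each of the following two cases.

\smallskip
\textbf{(N)} $1$ is not a Neumann eigenvalue, and $\iota=1$. Then $\phi$ solves $\Delta\phi+\phi=g$, $\p_N\phi|_\Gamma=0$.

\textbf{(R)} $1$ is a simple Neumann eigenvalue, its real eigenfunction $\psi$ satisfies $\na_\Gamma\psi\not\equiv0$, and $\iota=2$. Then
\begin{equation}\label{alpha}
\phi=\alpha(t)\psi,\qquad \alpha(t)=\kappa\int_\Omega g(t)\psi\,dx\Big/\int_\Gamma|\na_\Gamma\psi|^2\,dy .
\end{equation}

A change of frequency amounts to a dilation of $\Omega$. For any given shape, \eqref{NR} and (N) therefore exclude only countably many frequencies. In case (R) the force is weaker, and the amplitude is fixed by the boundary layer damping of \cite{DGLM,MSWZ}.

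Let $\chi(d)\in[0,1]$ be a cutoff which equals $1$ near $\Gamma$ and is supported in a collar where $(y,d)$ are coordinates. We look for
\begin{equation}\label{ansatz}
\rho^a=1+\sum_{j=1}^J\de^j(r_j+\chi c_j),\qquad
v^a=\sum_{j=1}^J\de^j\big(v_j+\chi a_j+\chi b_jN\big).
\end{equation}
The \emph{interior profiles} $r_j,v_j$ depend on $(t,\theta,x)$. The \emph{layer profiles} $a_j,b_j,c_j$ depend on $(t,\theta,y,z)$ and decrease rapidly in $z\ge0$ with all their derivatives, and $a_j$ is tangent to $\Gamma$. All profiles are smooth, are trigonometric polynomials in $\theta$, and vanish for $t\le0$. They are evaluated at $t=\de^2s$, $\theta=s$, $z=d/\de$. We write $\av{\cdot}$ for the mean in $\theta$.

With $V=\na\phi|_\Gamma$, which is tangent to $\Gamma$, the first profiles are
\begin{equation}\label{first}
v_1=\Re(e^{i\theta}\na\phi),\quad r_1=\Re(ie^{i\theta}\Delta\phi),\quad a_1=-\Re(e^{i\theta-\kappa z}V),\quad b_1=c_1=0 .
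\end{equation}
Let $\xi=\Re(-ie^{i\theta}\na\phi)$ be the displacement and $v_S=\av{\xi\cdot\na v_1}$ the Stokes drift. The \emph{streaming system} is
\begin{equation}\label{limit}
\left\{\begin{aligned}
&\p_tU+\curl U\times(U+v_S)-\mu\Delta U+\na\pi=f-\nu\av{r_1\na\div v_1},\\
&\div\big(U+\av{r_1v_1}\big)=0,\qquad U|_\Gamma=U_\Gamma,\qquad U=0\ \text{ for }t\le0,
\end{aligned}\right.
\end{equation}
with the slip velocity
\begin{equation}\label{slip}
U_\Gamma=-\frac14\Re\Big\{D_{\overline V}V+(2+3i)\,V\div_\Gamma\overline V-2i\,V\Delta\overline\phi\Big\}.
\end{equation}
Here $D$ is the covariant derivative on $\Gamma$. Since $U_\Gamma$ and $v_1$ are tangent to $\Gamma$, the boundary value and the divergence in \eqref{limit} are compatible. After lifting them, the classical theory of the Navier-Stokes equations gives a unique smooth solution on a maximal interval $(-\infty,T^*)$, with $T^*>0$.

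\subsection{Main results}

The first theorem provides the approximate solution. It needs no restriction on the amplitude.

\begin{thm}[Existence of the approximate solution]\label{thm-app}
Assume \eqref{NR} and either \textup{(N)} or \textup{(R)}. There exist profiles of all orders, defined for $t<T^*$, which satisfy \eqref{first} and
\[
\av{v_2}=U,\qquad\av{b_2}=0,\qquad c_2=0,
\]
with the following property. For each $J\ge2$, $v^a$ vanishes on $\Gamma$, and $(\rho^a,v^a)$ solves \eqref{CNSa} up to an error $R^a=(R^a_1,R^a_2)$ added to the right-hand side. For every $T<T^*$,
\begin{equation}\label{error}
|\p_s^l\na^nR^a|\le C_{J,T,l,n}\,\de^{J-n}\qquad\text{on }(-\infty,T/\de^2]\times\Omega .
\end{equation}
\end{thm}

The second theorem shows that the exact solution follows this expansion.

\begin{thm}[Stability of the remainder and streaming]\label{thm-main}
Under the same assumptions, let $0<T<T^*$ and suppose that
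\begin{equation}\label{Re}
\sup_{[0,T]\times\Gamma}|V|^2<2\mu .
\end{equation}
Then, for all small $\ep$, the system \eqref{CNS} has a unique strong solution with $(\rho^\ep,u^\ep)\in C([0,T];H^2)$ and $u^\ep\in L^2(0,T;H^3)$. There is an absolute constant $n_1$ such that, for each large $J$ and all small $\de$,
\begin{equation}\label{remainder}
\sup_{0\le s\le T/\de^2}\|(\rho-\rho^a,v-v^a)(s)\|_{H^2}\le C_J\,\de^{J-n_1}.
\end{equation}
In particular, on $[0,T]\times\Omega$,
\begin{equation}\label{conv}
\Big|\frac1{2\pi\ep}\int_{t-2\pi\ep}^tu^\ep(t',x)\,dt'-U(t,x)\Big|\le C\sqrt\ep+C\Big(1+\frac{d(x)}{\sqrt\ep}\Big)^{-2},
\end{equation}
and $u^\ep\to U$ in the sense of distributions on $(0,T)\times\Omega$.
\end{thm}

\begin{rmk}
Suppose that the wave is standing, that is, $\phi=\alpha(t)\psi(x)$ with $\psi$ real. This always holds in case \textup{(R)}. Then $v_S$ and the two means in \eqref{limit} vanish. Thus $U$ solves the incompressible Navier-Stokes equations, with the boundary value
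\[
U_\Gamma=-\frac{|\alpha|^2}{8}\big(\na_\Gamma|\na_\Gamma\psi|^2+4\,\Delta_\Gamma\psi\,\na_\Gamma\psi\big).
\]
In one tangential variable this is Rayleigh's law. Moreover,
\[
U_\Gamma\cdot\na_\Gamma\psi=-\tfrac12|\alpha|^2|\na_\Gamma\psi|^{3/2}\div_\Gamma\big(|\na_\Gamma\psi|^{1/2}\na_\Gamma\psi\big).
\]
If $\alpha\neq0$ and $U_\Gamma\equiv0$, the last divergence vanishes, and multiplying it by $\psi$ gives $\na_\Gamma\psi\equiv0$. Hence the no-slip condition is lost in the limit whenever $V\not\equiv0$.
\end{rmk}

\begin{rmk}
Condition \eqref{Re} says that the Reynolds number $|V|/(\beta\mu)$ of the oscillating layer is less than $2$. It does not involve the domain, the size of the wave in the interior, or the size of $U$.
\end{rmk}

\textbf{Organization of the paper:} Theorem \ref{thm-app} is proved in Section 2. In Section 3 we state the linear stability estimate and introduce the functionals for its proof, which occupies Section 4. Theorem \ref{thm-main} is proved in Section 5, and Section 6 comments on the hypotheses. The appendix contains an estimate for a damped transport equation.

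\section{Construction of the approximate solution}

We insert the series \eqref{ansatz}, with $J=\infty$ and $\chi=1$, into \eqref{CNSa}, and replace $\p_s$ by $\p_\theta+\de^2\p_t$. Profiles with index $j\le0$ are zero.

\subsection{Interior and boundary layer equations}

Let $(\rho^I,v^I)$ be the interior part of the series. Write $h(\rho^I)+\frac12|v^I|^2=\sum\de^jB_j$, so that $B_j-r_j$ depends only on profiles of index less than $j$. Let $\omega_j=\curl v_j$, and note that $\omega_1=0$. The interior equations of order $\de^j$ are
\begin{equation}\label{Ij}
\left\{\begin{aligned}
&\p_\theta r_j+\div v_j=-\p_tr_{j-2}-\sum_{0<l<j}\div(r_lv_{j-l}),\\
&\p_\theta v_j+\na B_j=M_j+\mathbf 1_{j=\iota}\na G,
\end{aligned}\right.
\end{equation}
where, with $(\cdot)_n$ denoting the coefficient of $\de^n$,
\begin{equation}\label{Mj}
M_j=-\p_tv_{j-2}-\sum_{l=2}^{j-1}\omega_l\times v_{j-l}+\big(Lv^I/\rho^I\big)_{j-2}+\mathbf 1_{j=4}f .
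\end{equation}

To get the layer equations, we subtract the interior equations from the full ones. We then expand the interior profiles, and the coefficients of the operators in the coordinates $(y,d)$, by Taylor's formula in $d=\de z$. Each resulting term has a layer profile as a factor. The continuity equation and the normal momentum equation at order $\de^{j-1}$, and the tangential momentum equation at order $\de^j$, read
\begin{equation}\label{Bj}
\left\{\begin{aligned}
&\p_zb_j=-\div_\Gamma a_{j-1}+Q_j^1,\qquad \p_zc_j=Q_j^2,\\
&(\p_\theta-\mu\p_z^2)a_j=-\na_\Gamma c_j-(v_j\cdot N|_\Gamma+b_j)\,\p_za_1+Q_j^3 .
\end{aligned}\right.
\end{equation}
The $Q_j^k$ are layer profiles determined by the profiles of index less than $j$, and $Q_j^1$ does not contain $r_{j-1}$, $v_{j-1}$ or $a_{j-1}$.

To check this structure, note that a power of $\de$ is lost only through $\p_N=\de^{-1}\p_z$. In the convection terms this derivative is multiplied by the normal velocity, which is $O(\de^2)$ in the layer because $v_1\cdot N|_\Gamma=b_1=0$. In the continuity equation it falls on the layer part of $\rho v\cdot N$, where $b_1=c_1=0$. In $\de^2L$ only the terms with two normal derivatives keep their order. They are $\mu\p_z^2$ on the tangential component and $\nu\p_z^2$ on the normal one, and the latter contributes $\nu\p_z^2b_{j-1}$ to $Q_j^2$.

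The boundary condition is
\begin{equation}\label{Dj}
v_j|_\Gamma+(a_j+b_jN)|_{z=0}=0 .
\end{equation}
Since $\mu\kappa^2=i$, the profiles \eqref{first} solve \eqref{Ij}, \eqref{Bj} and \eqref{Dj} for $j=1$.

\subsection{The damping term and the slip velocity}

We have $Q_2^1=Q_2^2=0$. With $E=e^{-\kappa z}$, it follows that
\begin{equation}\label{b2}
c_2=0,\qquad b_2=-\Re\big(e^{i\theta}\kappa^{-1}E\,\div_\Gamma V\big).
\end{equation}
Products of two first profiles contain only even harmonics, and $M_2=0$. The first harmonic of $v_2$ is therefore $\Re(e^{i\theta}\na\phi_2)$, where
\[
\Delta\phi_2+\phi_2=\mathbf 1_{\iota=2}\,g,\qquad\p_N\phi_2|_\Gamma=\kappa^{-1}\Delta_\Gamma\phi .
\]
In case (R), Green's formula shows that this problem is solvable if and only if
\begin{equation}\label{damp}
\frac{\alpha}{\kappa}\int_\Gamma|\na_\Gamma\psi|^2\,dy=\int_\Omega g\psi\,dx ,
\end{equation}
which is \eqref{alpha}.

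Next we average the equation for $a_2$. The curvature terms coming from $L$ are linear in $a_1$, so their mean is zero. We find
\[
\mu\,\p_z^2\av{a_2}=\big\langle D_{v_1}a_1+D_{a_1}v_1+D_{a_1}a_1+b^\sharp\p_za_1+\mu r_1\p_z^2a_1\big\rangle .
\]
Here the interior profiles are evaluated on $\Gamma$, and the last term comes from the factor $1/\rho$. The normal velocity in the layer is $\de^2b^\sharp$, with
\[
b^\sharp=z\,\p_N(v_1\cdot N)+b_2-b_2|_{z=0}
=\Re\Big(e^{i\theta}\Big[z(\Delta\phi-\div_\Gamma V)+\frac{1-E}{\kappa}\div_\Gamma V\Big]\Big).
\]
Since $\kappa/\overline\kappa=i$, this gives
\begin{align*}
2\mu\,\p_z^2\av{a_2}=\Re\Big\{&(|E|^2-E-\overline E)D_{\overline V}V+z\kappa E\,(\Delta\overline\phi-\div_\Gamma\overline V)V\\
&+i(E-|E|^2)V\div_\Gamma\overline V-E\,V\Delta\overline\phi\Big\}.
\end{align*}
The decaying solution satisfies $\av{a_2}|_{z=0}=\int_0^\infty z\,\p_z^2\av{a_2}\,dz$, and
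\[
\int_0^\infty zE\,dz=-i\mu,\qquad\int_0^\infty z|E|^2\,dz=\frac\mu2,\qquad\int_0^\infty z^2\kappa E\,dz=-2i\mu .
\]
Hence $\av{a_2}|_{z=0}=-U_\Gamma$. As $\av{b_2}=0$, condition \eqref{Dj} forces $\av{v_2}|_\Gamma=U_\Gamma$.

\subsection{The mean flow}

The mean of the second equation in \eqref{Ij}, at order $j+2$, can be solved for $\av{B_{j+2}}$ exactly when
\begin{equation}\label{Sj}
\av{M_{j+2}}\ \text{ is a gradient.}
\end{equation}
Profiles of index $j+1$ enter $\av{M_{j+2}}$ only through $\av{\omega_{j+1}\times v_1}$. Since $\av{v_1}=0$, only the oscillating part of $\omega_{j+1}$ matters, and it is given by $\p_\theta\omega_{j+1}=\curl M_{j+1}$. We use this formula to regard \eqref{Sj} as a condition on the profiles of index at most $j$. As $M_1=M_2=0$, the field $\omega_2$ does not depend on $\theta$, and \eqref{Sj} holds for $j\le1$.

For $j\ge2$, let $U_j=\av{v_j}$ and $\varpi=\curl U_j$. The contribution of $U_j$ to the oscillating part of $\omega_{j+1}$ is $-\curl(\varpi\times\xi)$. Since $\div\varpi=0$, we have the identity
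\[
\curl(\varpi\times\xi)\times v_1-\curl(\varpi\times v_1)\times\xi
=\na\big(\xi\cdot(\varpi\times v_1)\big)-\varpi\times(\xi\cdot\na v_1-v_1\cdot\na\xi).
\]
We average it and integrate by parts in $\theta$, using $v_1=\p_\theta\xi$. This shows that $-\av{\curl(\varpi\times\xi)\times v_1}$ equals $\varpi\times v_S$ up to a gradient, which is the vortex force of \cite{CL}.

For $j=2$ we have $(Lv^I/\rho^I)_2=Lv_2-\nu r_1\na\div v_1$. Thus \eqref{Sj}, the mean of the first equation in \eqref{Ij} and the mean of \eqref{Dj} form the system \eqref{limit}, and we take $U_2=U$. For $j\ge3$ they form the linear system
\begin{equation}\label{Uj}
\left\{\begin{aligned}
&\p_tU_j+\curl U_j\times(U+v_S)+\curl U\times U_j-\mu\Delta U_j+\na\pi_j=f_j,\\
&\div U_j=e_j,\qquad U_j|_\Gamma=-\av{a_j+b_jN}|_{z=0}.
\end{aligned}\right.
\end{equation}
The data $f_j$ and $e_j$ depend only on the profiles of index less than $j$ and on the oscillating part of $\omega_j$.

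\subsection{Proof of Theorem \ref{thm-app}}

Let $\mathcal J(y,d)$ be the Jacobian of the normal coordinates, and consider the formal excess mass
\[
\sum_j\de^j\mathcal M_j:=\sum_j\de^j\Big(\int_\Omega r_j\,dx+\de\int_\Gamma\int_0^\infty c_j\,\mathcal J(y,\de z)\,dz\,dy\Big).
\]
We argue by induction on $j\geq2$. Suppose that the profiles of index less than $j$ are known, and that they satisfy \eqref{Ij}, \eqref{Bj}, \eqref{Dj}, \eqref{Sj} and $\av{\mathcal M_l}=0$ at these orders. In case (R), suppose also that the problem of Step 2 below is solvable for the first harmonic. For $j=2$ all this has been checked above.

\textit{Step 1.} We obtain $b_j$ and $c_j$ from \eqref{Bj} by integrating from $z=\infty$. Then \eqref{Dj} prescribes $v_j\cdot N|_\Gamma$, so the right-hand side of the equation for $a_j$ is known. Two integrations from $z=\infty$ give $\av{a_j}$.

\textit{Step 2.} For a harmonic $e^{in\theta}$ with $n\ne0$, eliminating $v_j$ from \eqref{Ij} leaves a Neumann problem for $\Delta+n^2$ with smooth data. By \eqref{NR} it has a unique smooth solution, except when $|n|=1$ in case (R). In that case it is solvable by hypothesis, and we may add to $(r_j,v_j)$ the free wave
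\begin{equation}\label{free}
\Re\big(\alpha_j(t)e^{i\theta}(-i\psi,\na\psi)\big).
\end{equation}

\textit{Step 3.} For $n\ne0$, the corresponding harmonic of $a_j$ is the rapidly decreasing solution of an equation with operator $in-\mu\p_z^2$. Its value at $z=0$ is given by \eqref{Dj}.

\textit{Step 4.} For $j\geq3$ we solve \eqref{Uj}, and we must check that its divergence and boundary data are compatible. Choose temporarily any $U_j$ with the prescribed normal trace. Integrate the interior and layer residuals of the continuity equation as in the definition of the mass. By the divergence theorem, the result is
\[
(\p_\theta+\de^2\p_t)\sum_l\de^l\mathcal M_l-\int_\Gamma\rho\,v\cdot N|_{z=0}\,dy .
\]
The mean of its coefficient of $\de^j$ vanishes, because $\av{\mathcal M_{j-2}}=0$ and $v\cdot N|_{z=0}$ vanishes up to order $j$. The layer residual vanishes up to order $j-1$ by Step 1, so it does not contribute to this coefficient. Therefore $\int_\Omega(\div U_j-e_j)\,dx=0$, which is the compatibility condition.

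After a lifting by the stationary Stokes problem, \eqref{Uj} is a Stokes evolution problem with lower order terms. Its data are smooth and vanish for $t\le0$, so it has a smooth solution for $t<T^*$. This solution does not depend on $\alpha_j$, since \eqref{free} is irrotational.

\textit{Step 5.} Condition \eqref{Sj} at order $j-2$ determines $\av{B_j}$, hence $\av{r_j}$, up to a function of $t$. We fix this function by $\av{\mathcal M_j}=0$.

\textit{Step 6.} In case (R) it remains to choose $\alpha_j$ so that Step 2 is solvable at order $j+1$. In \eqref{Ij} at that order, \eqref{free} appears only in products with first profiles, and these have even harmonics. Thus $\alpha_j$ affects the first harmonic only through the Neumann datum $-b_{j+1}|_{z=0}$, and there only through $\div_\Gamma a_j$. The computation leading to \eqref{damp} shows that the solvability condition prescribes $\alpha_j\kappa^{-1}\int_\Gamma|\na_\Gamma\psi|^2$ as a known smooth function of $t$. This determines $\alpha_j$ and closes the induction.

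Finally we truncate at order $J$. The equations hold up to order $\de^{J-1}$, Taylor remainders are absorbed by the decay in $z$, and the terms due to $\chi$ are $O(\de^\infty)$. Each space derivative costs at most a factor $\de^{-1}$. This proves \eqref{error}, and \eqref{Dj} gives $v^a|_\Gamma=0$. \qed

\section{Energy functionals and main strategy}

\subsection{The linearized system}

Fix $J\geq2$, and choose $T'\in(T,T^*)$ such that $A:=\sup_{[0,T']\times\Gamma}|V|$ satisfies $A^2<2\mu$. We multiply all profiles by a function of $t$ with values in $[0,1]$, equal to $1$ for $t\le T$ and to $0$ for $t\ge T'$, and keep the same notation. Then $(\rho^a,v^a)$ is defined for all $s\in\mathbb R$.

Put $v^B=\chi a_1$ and $\Theta=(1+d/\de)^{-2}$. Since $b_1=c_1=c_2=0$ and $v^B\cdot N=0$, we have
\begin{equation}\label{bounds}
\begin{gathered}
\rho^a=1+\de r_1+O(\de^2),\qquad v^a=\de v_1+\de v^B+O(\de^2),\qquad \na v^a=\de\na v_1+\de\na v^B+O(\de\Theta+\de^2),\\
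v^B,\ \div v^B,\ \de\na v^B=O(\Theta),\qquad \curl v^a=O(\Theta+\de^2),\qquad \de^2\na^2v^a=O(\de\Theta+\de^3),\\
\na\rho^a,\ \na^2\rho^a,\ \div v^a,\ \de\na\div v^a=O(\de).
\end{gathered}
\end{equation}
These bounds also hold for all derivatives in $(t,\theta)$.

The linearization of \eqref{CNSa} at $(\rho^a,v^a)$, for the unknown $W=(\sigma,w)$, is
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\p_s\sigma+\div m=F_1,\\
&\p_sw+\na B=\frac{\de^2}{\rho^a}Lw-\curl w\times v^a-\curl v^a\times w-\frac{\de^2Lv^a}{(\rho^a)^2}\,\sigma+F_2,\qquad w|_\Gamma=0 .
\end{aligned}\right.
\end{equation}
Here $B$ and $m$ are the linearized Bernoulli function and momentum:
\begin{equation}\label{H}
Y:=\begin{pmatrix}B\\ m\end{pmatrix}=HW,\qquad H=\begin{pmatrix}h'(\rho^a)&(v^a)^{\mathsf T}\\ v^a&\rho^aI\end{pmatrix}.
\end{equation}
We shall use that $H$ is symmetric, that $H=I+O(\de)$, and that $m|_\Gamma=0$.

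\begin{prop}[Linear stability]\label{prop-lin}
There are $C,\de_0>0$ such that the following holds for $\de\le\de_0$ and $S\le T/\de^2$. If $\sigma\in C([0,S];H^1)$ and $w\in L^2(0,S;H^2)\cap H^1(0,S;L^2)$ solve \eqref{lin} with $W(0)=0$, then
\[
\|W\|_{H^1((0,S)\times\Omega)}+\|w\|_{L^2(0,S;H^2)}\le C\de^{-6}\big(\|F_1\|_{L^2(0,S;H^1)}+\|F_2\|_{L^2(0,S;L^2)}\big).
\]
\end{prop}

Condition \eqref{Re} is used only in the next lemma. Set $\mu_0=\frac13(\mu-A\sqrt{\mu/2})>0$.

\begin{lem}\label{lem-layer}
For small $\de$ and $w\in H^1_0(\Omega)$, we have $\|\Theta^{1/2}w\|_{L^2}\le C\de\|\na w\|_{L^2}$ and
\[
\de\max\Big\{\Big|\int_\Omega(w\cdot\na v^B)\cdot w\Big|,\ \Big|\int_\Omega(\curl w\times v^B)\cdot w\Big|\Big\}\le(\mu-2\mu_0)\,\de^2\|\na w\|_{L^2}^2 .
\]
\end{lem}

\begin{proof}
The first bound is Hardy's inequality. Along a normal line, $|w|^2\le d\int_0^d|\p_Nw|^2$. Since $\int_0^\infty ze^{-2\beta z}dz=\mu/2$ and $\mathcal J=1+O(d)$, we get, with norms taken over the collar,
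\begin{equation}\label{sharp}
\big\||v^B|\,w\big\|_{L^2}\le A\|e^{-\beta d/\de}w\|_{L^2}\le(1+C\de)A\sqrt{\mu/2}\ \de\,\|\p_Nw\|_{L^2}.
\end{equation}
We have $(\curl w\times v^B)\cdot w=\frac12v^B\cdot\na|w|^2-(w\cdot\na w)\cdot v^B$. The first term has integral $O(\int\Theta|w|^2)=O(\de^2\|\na w\|^2_{L^2})$, and the second is bounded by \eqref{sharp}.

For the other integral, write $w=w_NN+w_\Gamma$ with $w_\Gamma\cdot N=0$. Up to $O(\int\Theta|w|^2)$, it equals $\int w_N\p_Nv^B\cdot w_\Gamma$, and hence $-\int v^B\cdot\p_N(w_Nw_\Gamma)$. We apply \eqref{sharp} to $w_N$ and to $w_\Gamma$, and use $2\|\p_Nw_N\|_{L^2}\|\p_Nw_\Gamma\|_{L^2}\le\|\na w\|_{L^2}^2$.
\end{proof}

\subsection{Energy functionals}

To prove Proposition \ref{prop-lin}, we extend $F=(F_1,F_2)$ by zero outside $(0,S)$ and $W$ by zero for $s<0$. We continue $W$ as a solution of \eqref{lin} for all $s>S$. For fixed $\de$ this is done by the usual iteration between a transport equation and a parabolic system.

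For large $s$ the coefficients are constant and \eqref{lin} defines a contraction semigroup on $L^2$. Starting from a time at which $w\in H^2$, we see that $W$ and $\p_sW$ remain bounded in $L^2$. By \eqref{relax} below and Lemma \ref{lem-relax}, $W$ then remains bounded in $H^1\times H^2$.

Let $\gamma=K\de^2$, where $K\ge1$ will be chosen later and $\de\le1/K$. \emph{Until the end of Section 4, $W$, $Y$ and $F$ stand for $e^{-\gamma s}W$, $e^{-\gamma s}Y$ and $e^{-\gamma s}F$.} They solve \eqref{lin} on $\mathbb R\times\Omega$ with $\p_s$ replaced by $\p_\gamma=\p_s+\gamma$, and all the norms below are finite. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\mathbb R\times\Omega)$, and $\tau$ for the frequency dual to $s$.

Fix a smooth, even, positive function $\Lambda_0$ with $\Lambda_0(\tau)=1/|\tau|$ for $|\tau|\ge1$. For $R\ge1$, let $\Lambda$ be the Fourier multiplier in $s$ with symbol $\Lambda(\tau)=\Lambda_0(\tau/R)$. The \emph{action norm} is
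\[
\|\varphi\|_*=\|\Lambda^{1/2}\varphi\|\le C\|\varphi\| .
\]
We set
\begin{gather*}
\cF=\|F_1\|_{L^2H^1}+\|F_2\|,\qquad \cD=\|W\|+\|\p_sW\|+\|\na W\|,\\
\cZ=\|W\|_*+\de\cD+\de^{-3}\cF,\qquad \cX=\|\na w\|_*+\cZ .
\end{gather*}
Constants $C$, and those implied by $\lesssim$, do not depend on $R$, $K$ or $\de$. Constants $C_R$ may depend on $R$, but not on $K$ or $\de$. We shall choose first $R$, then $K$, then $\de$.

For a coefficient $c(s,x)$ whose Fourier transform in $s$ is a measure, let
\[
|c|_{\rm F}(x)=\int(1+|\eta|)^2\,|\hat c|(d\eta,x).
\]
Our coefficients are smooth functions of $(t,\theta)=(\de^2s,s)$, periodic in $\theta$ and constant outside $0\le t\le T'$. Expanding in Fourier series in $\theta$, we see that $|c|_{\rm F}$ is controlled by finitely many derivatives in $(t,\theta)$. Hence \eqref{bounds} holds for $|\cdot|_{\rm F}$.

\begin{lem}\label{lem-mult}
For each $x$ and both signs,
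\begin{align}
\|[\Lambda^{\pm1/2},c]\varphi\|_{L^2_s}&\le CR^{-1}|c|_{\rm F}\,\|\Lambda^{\pm1/2}\varphi\|_{L^2_s},\label{M1}\\
\|\Lambda^{-1/2}[\Lambda,c]\varphi\|_{L^2_s}&\le CR^{-1}|c|_{\rm F}\,\|\Lambda^{1/2}\varphi\|_{L^2_s},\label{M2}\\
\|\Lambda^{-1/2}[\Lambda\p_s,c]\varphi\|_{L^2_s}&\le C_R\,|c|_{\rm F}\,\|\Lambda^{1/2}\varphi\|_{L^2_s}.\label{M3}
\end{align}
In particular, multiplication by $c$ has norm at most $C|c|_{\rm F}$ for both weights $\Lambda^{\pm1/2}$.
\end{lem}

\begin{proof}
We have $|\Lambda'|\le CR^{-1}\Lambda$ and $\Lambda(\tau)/\Lambda(\tau')\le C(1+|\tau-\tau'|)$. Therefore
\[
\big|(\Lambda(\tau)/\Lambda(\tau'))^{\pm1/2}-1\big|\le CR^{-1}(1+|\tau-\tau'|)^2,
\]
and \eqref{M1} and \eqref{M2} follow from Young's inequality for convolutions. The symbol $\tau\Lambda(\tau)$ is bounded by $CR$ and equals $\pm R$ for $\pm\tau\ge R$. So $\tau\Lambda(\tau)-\tau'\Lambda(\tau')$ vanishes unless $|\tau|,|\tau'|\le R+|\tau-\tau'|$. In that case $(\Lambda(\tau)\Lambda(\tau'))^{-1/2}\le C(1+|\tau-\tau'|)$, which gives \eqref{M3}.
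\end{proof}

From this lemma, \eqref{bounds} and \eqref{H}, we obtain
\begin{equation}\label{YW}
\|Y-W\|_*\lesssim\de\|W\|_*,\qquad\|\na(m-w)\|_*\lesssim\de\cX+\cZ,\qquad\|\na m\|_*\lesssim\cX .
\end{equation}

\subsection{Main strategy}

The proof of Proposition \ref{prop-lin} has three steps.

\textbf{Step 1. Energy estimates.} These do not close by themselves. They show that $\cD$ exceeds $\|W\|_*$ by a factor of at most $\de^{-3/4}$, so that $\cZ$ is essentially $\|W\|_*$.

\textbf{Step 2. The non-resonant part.} At time frequency $\tau$, the solution is within $O(\de\cX)$ of the inviscid modes whose eigenfrequency is close to $\tau$.

\textbf{Step 3. The action.} We test \eqref{lin} with $\Lambda Y$. The interactions between high acoustic frequencies cancel exactly, because $H$ is symmetric and $\tau\Lambda(\tau)$ is locally constant for large $|\tau|$. The other terms of order $\de$ are reduced to order $\de^2$ by Step 2 and \eqref{NR}.

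\section{Estimates for the linearized system}

\subsection{Energy estimates}

\begin{lem}\label{lem-energy}
For small $\de$,
\begin{equation}\label{energy}
\|W\|_{L^\infty L^2}^2+\de^2\|\na w\|^2\lesssim\de\|W\|^2+\de^{-2}\big(\|F_1\|^2+\|F_2\|_{L^2H^{-1}}^2\big).
\end{equation}
The same bound holds with $\gamma=0$ on an interval $(0,S)$, for solutions $W\in L^2(0,S;H^1\times H_0^1)$ with $W(0)=0$.
\end{lem}

\begin{proof}
We use the identity $\na(v^a\cdot w)+\curl w\times v^a+\curl v^a\times w=v^a\cdot\na w+w\cdot\na v^a$, and test \eqref{lin} with $(h'(\rho^a)\sigma,\rho^aw)$. The contributions of $\div(\rho^aw)$ and $\na(h'(\rho^a)\sigma)$ cancel. The terms in $\gamma$ have a good sign, and the viscous term gives at least $\mu\de^2\|\na w\|^2$.

The contribution of $\de\,w\cdot\na v^B$ is bounded by Lemma \ref{lem-layer}, up to $C\de\|w\|^2$. By \eqref{bounds}, the remaining terms without $F$ are $O(\de\|W\|^2)$, after an integration by parts in the transport terms. Young's inequality for the source terms gives \eqref{energy}.
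\end{proof}

To estimate the derivatives of $\sigma$, we rewrite \eqref{lin} as
\begin{equation}\label{const}
(\p_\gamma+v^a\cdot\na)\sigma+\div w=G_1,\qquad \rho^a\p_\gamma w+\na\sigma-\de^2Lw=G_2,
\end{equation}
where
\begin{align*}
G_1&=F_1-\div((\rho^a-1)w)-\sigma\div v^a,\\
G_2&=\rho^a(F_2-v^a\cdot\na w-w\cdot\na v^a)-\de^2\sigma Lv^a/\rho^a+\na\sigma-\rho^a\na(h'(\rho^a)\sigma).
\end{align*}
Let $L^{-1}$ be the inverse of $L$ with the Dirichlet condition, and put $\cA=\div L^{-1}\na$. Eliminating $\div w$ from \eqref{const} gives the damped transport equation
\begin{equation}\label{relax}
\de^2(\p_\gamma+v^a\cdot\na)\sigma+\cA\sigma=\de^2G_1-\div L^{-1}(\rho^a\p_\gamma w-G_2).
\end{equation}

\begin{lem}\label{lem-D}
For small $\de$,
\begin{equation}\label{D}
\cD+\de^2\|w\|_{L^2H^2}\lesssim\de^{-3/4}\|W\|_*+\de^{-2}\cF .
\end{equation}
Consequently $\cZ\le2\|W\|_*+2\de^{-3}\cF$.
\end{lem}

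\begin{proof}
By \eqref{bounds} and Hardy's inequality, $\|G_1\|+\|G_2\|\lesssim\de\cD+\cF$. The ellipticity of $L$ gives $\de^2\|w\|_{L^2H^2}\lesssim\cD+\cF$, and then $\de^2\|G_1\|_{L^2H^1}\lesssim\de\cD+\cF$.

The first equation in \eqref{const} gives $\|\p_s\sigma\|\lesssim\|\na w\|+\de\cD+\cF$. We test the second one with $\p_sw$. Since $(Lw,\p_sw)=0$ and $(\na\sigma,\p_sw)=(\p_s\sigma,\div w)$, we get the same bound for $\|\p_sw\|$.

We now apply Lemma \ref{lem-relax} with $k=1$ to \eqref{relax}. As $\de^2\|v^a\|_{W^{2,\infty}}\lesssim\de$, it yields
\[
\|\sigma\|_{L^2H^1}\lesssim\|\sigma\|+\|\na w\|+\de\cD+\cF .
\]
For small $\de$, these bounds and \eqref{energy} give
\[
\cD\lesssim\|W\|+\|\na w\|+\cF\lesssim\de^{-1/2}\|W\|+\de^{-2}\cF .
\]
Since $\Lambda(\tau)\gtrsim(1+|\tau|)^{-1}$, H\"older's inequality in $\tau$ gives $\|W\|\lesssim\|W\|_*^{2/3}\cD^{1/3}$. Young's inequality then gives \eqref{D}.
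\end{proof}

\subsection{The non-resonant part}

Let $\Sigma=\{\pm\lambda_j:j\ge0\}$. Choose $\tau_0=\tau_0(R)\in(0,1/4]$ such that
\begin{equation}\label{tau0}
\eta,\eta'\in\Sigma\cap[-R-3,R+3],\quad|\eta-\eta'-1|\le3\tau_0\qquad\Longrightarrow\qquad\eta-\eta'=1 .
\end{equation}
Let $\mathbb P$ be the Leray projector and $\mathbb Q=I-\mathbb P$. Both are bounded on $L^2$ and on $H^1$. Put
\[
p=\mathbb Pw,\qquad q=\mathbb Qm=\na\Phi,\qquad\int_\Omega\Phi\,dx=0 ,
\]
so that $m=p+q+\mathbb P(m-w)$, $\Delta\Phi=\div m$ and $\p_N\Phi|_\Gamma=0$.

The superscript ``low'' denotes the restriction to the frequencies $|\tau|\le R+2$. Let $(\psi_j)$ be a real orthonormal basis of Neumann eigenfunctions, and write $\Phi=\sum_{j\ge1}\Phi_j(s)\psi_j$. The resonant parts are
\[
p^\res=\mathbf 1_{|\tau|<\tau_0}\,p,\qquad
\Phi^\res=\sum_{j\ge1}\big(\mathbf 1_{||\tau|-\lambda_j|<\tau_0}\Phi_j^\low\big)\psi_j,\qquad
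Y^\res=\big(-\p_\gamma\Phi^\res,\ \na\Phi^\res+p^\res\big).
\]

\begin{lem}\label{lem-slave}
For every $\varrho\ge1/4$,
\begin{equation}\label{S1}
\|\mathbf 1_{|\tau|\ge\varrho}\,p\|_*\le C\varrho^{-1/2}\de\cX .
\end{equation}
Moreover $\|q^\low\|_{L^2H^1}\le C_R\cZ$, and
\begin{equation}\label{S2}
\|p-p^\res\|_*+\|Y^\low-Y^\res\|+\|q^\low-\na\Phi^\res\|_{L^2H^1}\le C_R\,\de\cX .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{bounds}, Lemma \ref{lem-mult} and Hardy's inequality, the momentum equation has the form
\begin{equation}\label{mom}
\p_\gamma w+\na B=\mathfrak f_0+\de\div\mathfrak f_1,\qquad\|\mathfrak f_0\|_*+\|\mathfrak f_1\|_*\lesssim\de\cX .
\end{equation}
We take the Fourier transform in $s$, omit the hats, and set $\zeta=\gamma+i\tau$.

\underline{The solenoidal part.} We use a corrector in the manner of Kato \cite{Kato}. For $0<\ell\le1$ there is a field $\mathfrak a$ with $\mathfrak a=0$ and $\p_N\mathfrak a=p\times N$ on $\Gamma$, such that
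\[
\|\mathfrak a\|_{H^1}+\ell\|\mathfrak a\|_{H^2}\lesssim\ell^{1/2}\|p\|_{L^2(\Gamma)}+\ell\|p\|_{H^{1/2}(\Gamma)} .
\]
In each boundary chart, it is obtained by multiplying the tangential Fourier transform of the datum by $d\exp(-d\sqrt{\ell^{-2}+|k|^2})$. The field $\tilde p=\curl\mathfrak a$ is divergence free, and it equals $p$ on $\Gamma$ because $p\cdot N=0$. By the trace inequality $\|p\|_{L^2(\Gamma)}^2\lesssim\|p\|_{L^2}\|p\|_{H^1}$,
\[
\|\tilde p\|_{L^2}+\ell\|\na\tilde p\|_{L^2}\le\tfrac12\|p\|_{L^2}+C_1\ell\|\na w\|_{L^2}.
\]
We test \eqref{mom} with $p-\tilde p\in H^1_0$, which is orthogonal to gradients. This gives
\[
|\zeta|\,\|p\|_{L^2}\big(\tfrac12\|p\|_{L^2}-C_1\ell\|\na w\|_{L^2}\big)\lesssim\big(\|\mathfrak f_0\|_{L^2}+\de\ell^{-1}\|\mathfrak f_1\|_{L^2}\big)\big(\|p\|_{L^2}+\ell\|\na w\|_{L^2}\big).
\]
Take $\ell=\de(1+|\tau|)^{-1/2}$. Whether or not $\|p\|_{L^2}\ge4C_1\ell\|\na w\|_{L^2}$, we obtain
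\begin{equation}\label{zp}
|\zeta|\,\|p\|_{L^2}\lesssim(1+|\tau|)^{1/2}\big(\|\mathfrak f_0\|_{L^2}+\|\mathfrak f_1\|_{L^2}+\de\|\na w\|_{L^2}\big).
\end{equation}
Integration against $\Lambda(\tau)\,d\tau$ gives \eqref{S1} and the bound on $p-p^\res$.

\underline{The acoustic part.} We now restrict to $|\tau|\le R+2$, where $\|\cdot\|$ and $\|\cdot\|_*$ are equivalent. The equation $\Delta\Phi=F_1-\zeta\sigma$ gives $\|q^\low\|_{L^2H^1}\le C_R\cZ$.

Next, $\zeta\int_\Omega\sigma=\int_\Omega F_1$ and $|\zeta|\ge\de^2$. Together with \eqref{YW}, this shows that the spatial mean of $B^\low$ has norm at most $C\de\cZ$. By \eqref{mom},
\[
\na(\zeta\Phi+B)=\mathfrak f_0+\de\div\mathfrak f_1-\zeta p+\zeta\,\mathbb Q(m-w).
\]
We use \eqref{zp}, \eqref{YW} and Ne\v cas' inequality $\|\varphi\|_{L^2}\lesssim\|\na\varphi\|_{H^{-1}}+|\int_\Omega\varphi|$. They give $\|(\zeta\Phi+B)^\low\|\le C_R\de\cX$. The same bound then holds for
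\[
(\zeta^2-\Delta)\Phi=\zeta(\zeta\Phi+B)-\zeta(B-\sigma)-F_1 .
\]
If $|\tau|\le R+2$ and $||\tau|-\lambda_j|\ge\tau_0$, then $|\zeta^2+\lambda_j^2|\ge|\tau^2-\lambda_j^2|\ge(1+\lambda_j^2)/C_R$. Hence $\|\Phi^\low-\Phi^\res\|_{L^2H^2}\le C_R\de\cX$. Together with the bounds on $\zeta\Phi+B$, on $p-p^\res$ and on $m-w$, this proves \eqref{S2}.
\end{proof}

\subsection{Estimate of the action}

\begin{lem}\label{lem-action}
If $R$ is large enough, then $K\|W\|_*^2\le C_R\cZ^2$ for all small $\de$.
\end{lem}

\begin{proof}
We call a term \emph{negligible} if it is bounded by
\[
\de^2\big(CR^{-1/2}\cX^2+C_R\,\de\cX^2+C_R\,\cZ\cX\big).
\]

The Fourier transforms in $s$ of $r_1$ and $v_1$ concentrate at $\pm1$ on the scale $\de^2$. In this proof we replace $r_1$ and $v_1$ by their restrictions to $||\tau|-1|\le\tau_0$. This changes them and their space derivatives by $O(\de^\infty)$ in $|\cdot|_{\rm F}$, so \eqref{bounds} still holds for $\de$ small in terms of $R$. The field $v_1$ is still a gradient and tangent to $\Gamma$. In case (R), $r_1$ and $v_1$ are still multiples of $\psi$ and $\na\psi$ at each time.

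We test \eqref{lin} with $\Lambda Y$. Since $m|_\Gamma=0$, we have $(\div m,\Lambda B)+(\na B,\Lambda m)=0$. Hence
\begin{equation}\label{id}
\gamma(W,\Lambda Y)+I_0=(F,\Lambda Y)+I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{gather*}
I_0=(\Lambda\p_sW,HW),\qquad I_1=\de^2(Lw/\rho^a,\Lambda m),\qquad I_2=-\big(\curl v^a\times w+\de^2\sigma Lv^a/(\rho^a)^2,\Lambda m\big),\\
I_3=-\big(\curl w\times(v^a-\de v_1),\Lambda m\big),\qquad I_4=-\de(\curl w\times v_1,\Lambda m).
\end{gather*}
By \eqref{YW}, $\gamma(W,\Lambda Y)\ge\frac12K\de^2\|W\|_*^2$, and $(F,\Lambda Y)$ is negligible.

\underline{The acoustic interactions $I_0$.} The operator $\Lambda\p_s$ is skew and $H$ is symmetric, so
\[
2I_0=([H,\Lambda\p_s]W,W).
\]
By \eqref{bounds}, $H=I+\de H_1+\de H^B+O(\de^2)$, with
\[
H_1=\begin{pmatrix}h''(1)r_1&v_1^{\mathsf T}\\ v_1&r_1I\end{pmatrix},\qquad
H^B=\begin{pmatrix}0&(v^B)^{\mathsf T}\\ v^B&0\end{pmatrix}.
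\]
By \eqref{M3}, the last two terms of $H$ contribute at most $C_R(\de\|\Theta w\|_*\|\sigma\|_*+\de^2\|W\|_*^2)$. This is negligible by Hardy's inequality.

Multiplication by $H_1$ shifts frequencies by at most $5/4$. The commutator $[H_1,\Lambda\p_s]$ therefore involves only $|\tau|\le R+2$, in both arguments. By \eqref{M3}, \eqref{YW} and \eqref{S2},
\[
I_0=\de\,(\Lambda\p_sY^\res,H_1Y^\res)+\text{negligible terms}.
\]
Now $Y^\res$ is a finite sum of pieces, each with spectrum within $\tau_0$ of its eigenfrequency $\eta\in\Sigma$. By \eqref{tau0}, two pieces interact only if $\eta-\eta'=\pm1$. By \eqref{NR}, one of $\eta,\eta'$ is then $0$ and the other is $\pm1$. This is impossible in case (N).

In case (R), one piece has the form $(0,p')$ with $\mathbb Pp'=p'$, and the other has the form $(e(s)\psi,e'(s)\na\psi)$. The operator $\Lambda\p_s$ preserves both forms. At each time their pairing through $H_1$ is a multiple of $\int_\Omega\psi\na\psi\cdot p'\,dx=0$. Thus $I_0$ is negligible in both cases.

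\underline{The viscous term $I_1$.} Integration by parts gives
\[
I_1=-\de^2\big(\mu\na w+\mu'(\div w)I,\ \na((\Lambda m)/\rho^a)\big).
\]
By Lemma \ref{lem-mult} and \eqref{YW},
\[
\big\|\Lambda^{-1/2}\big(\na((\Lambda m)/\rho^a)-\Lambda\na w\big)\big\|\lesssim\de\cX+\cZ .
\]
Hence $I_1\le-\mu\de^2\|\na w\|_*^2$ up to negligible terms.

\underline{The boundary layer terms $I_2$ and $I_3$.} The part of $I_2$ containing $\sigma$ is bounded by
\[
C\|\sigma\|_*\big(\de\|\Theta m\|_*+\de^3\|m\|_*\big)\lesssim\de^2\cZ\cX .
\]
Both $\curl v^a\times w$ and $\curl w\times(v^a-\de v_1)$ have action norm $O(\de\|\na w\|_*)$. By \eqref{YW}, we may therefore replace $m$ by $w$ in the remaining terms.

Let $w^\flat=\Lambda^{1/2}w$. As $(\curl v^a\times w^\flat)\cdot w^\flat=0$, \eqref{M1} gives
\[
|(\curl v^a\times w,\Lambda w)|\le CR^{-1}\|(\Theta+\de^2)^{1/2}w\|_*^2\le CR^{-1}\de^2\|\na w\|_*^2 .
\]
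So $I_2$ is negligible. In the same way, $I_3$ differs from $-\de(\curl w^\flat\times v^B,w^\flat)$ by at most
\[
CR^{-1}\de\|\na w\|_*\|\Theta w\|_*+C\de^2\cX\cZ .
\]
By Lemma \ref{lem-layer}, $I_3\le(\mu-2\mu_0)\de^2\|\na w\|_*^2$ up to negligible terms.

\underline{The vortex term $I_4$.} We have $\curl w=\curl p$ and $m=p+q+\mathbb P(m-w)$. The last part of $m$ is negligible by \eqref{YW}. It remains to bound
\[
T_1=\de(\curl p\times v_1,\Lambda p),\qquad T_2=\de(\curl p\times v_1,\Lambda q).
\]

Since $\curl v_1=0$ and $\Lambda p$ is orthogonal to gradients, $T_1=\de(v_1\cdot\na p+p\cdot\na v_1,\Lambda p)$. Thus $2T_1=\de\,\mathfrak b(p,p)$, for the symmetric form
\[
\mathfrak b(p',p'')=(v_1\cdot\na p'+p'\cdot\na v_1,\Lambda p'')+(v_1\cdot\na p''+p''\cdot\na v_1,\Lambda p').
\]
We integrate by parts in the term $v_1\cdot\na p''$, using $v_1\cdot N|_\Gamma=0$. The terms with a derivative of $p'$ combine into $([\Lambda,v_1]\cdot\na p',p'')$, so \eqref{M2} gives
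\[
|\mathfrak b(p',p'')|\le C\big(R^{-1}\|\na p'\|_*+\|p'\|_*\big)\|p''\|_* .
\]
Write $p=p_0+p_1$ with $p_0=\mathbf 1_{|\tau|<1/4}\,p$. The spectrum of $v_1$ lies in $|\tau|\ge3/4$, so $\mathfrak b(p_0,p_0)=0$ and $\mathfrak b(p,p)=\mathfrak b(p+p_0,p_1)$. By \eqref{S1}, $|T_1|\le C\de^2(R^{-1}\cX+\cZ)\cX$, which is negligible.

On $\Gamma$ the field $v_1\times\Lambda q$ is normal, since both factors are tangent. Integration by parts therefore produces no boundary term, and
\[
T_2=\de\big(p,\curl(v_1\times\Lambda q)\big).
\]
The part $q-q^\low$ interacts only with $\mathbf 1_{|\tau|\ge R}\,p$. By \eqref{S1} and \eqref{YW}, it contributes at most $CR^{-1/2}\de^2\cX^2$. The part $q^\low$ contributes
\begin{align*}
\de\big(p-p^\res,\curl(v_1\times\Lambda q^\low)\big)&+\de\big(p^\res,\curl(v_1\times\Lambda(q^\low-\na\Phi^\res))\big)\\
&+\de\big(p^\res,\curl(v_1\times\Lambda\na\Phi^\res)\big).
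\end{align*}
The first two terms are at most $C_R\de^2\cX\cZ$ by Lemma \ref{lem-slave}. By \eqref{tau0}, the third involves only modes with $\lambda_j=1$. There is none in case (N), and in case (R) we have $v_1\times\na\psi=0$. So the third term vanishes, and $I_4$ is negligible.

\underline{Conclusion.} Inserting these bounds into \eqref{id} and dividing by $\de^2$, we obtain
\[
\tfrac12K\|W\|_*^2+2\mu_0\|\na w\|_*^2\le CR^{-1/2}\cX^2+C_R\,\de\cX^2+C_R\,\cZ\cX .
\]
Recall that $\cX=\|\na w\|_*+\cZ$. For $R$ large and then $\de$ small, Young's inequality absorbs the terms in $\|\na w\|_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-lin}]
Fix $R$ as in Lemma \ref{lem-action}. Together with Lemma \ref{lem-D}, that lemma gives
\[
K\|W\|_*^2\le8C_R\big(\|W\|_*^2+\de^{-6}\cF^2\big).
\]
Take $K=16C_R+1$. Then $\|W\|_*\le\de^{-3}\cF$, and \eqref{D} gives $\cD+\|w\|_{L^2H^2}\lesssim\de^{-6}\cF$. Since $e^{-KT}\le e^{-\gamma s}\le1$ on $[0,S]$, the weight can be removed.
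\end{proof}

\section{Proof of Theorem \ref{thm-main}}

We use the following local existence result of Valli \cite{Val}.

\begin{thm}\label{thm-local}
Fix $\de$ and a smooth force. Let $\rho_0\in H^2$ with $1/2\le\rho_0\le2$, and let $v_0\in H^2\cap H^1_0$. Then \eqref{CNSa} has a unique solution with these data and with $v|_\Gamma=0$, such that
\[
(\rho,v)\in C([0,S];H^2),\qquad v\in L^2(0,S;H^3),\qquad\p_s(\rho,v)\in C([0,S];L^2)\cap L^2(0,S;H^1).
\]
The time $S>0$ is bounded below in terms of $\|(\rho_0,v_0)\|_{H^2}$.
\end{thm}

As in \cite{Gre}, the accuracy of the approximate solution will pay for the powers of $\de$ lost in the estimates. From now on $\gamma=0$, and the time norms are taken on $(0,S)$, where $S\le T/\de^2$ is less than the lifespan of the solution. Let $W=(\sigma,w)=(\rho-\rho^a,v-v^a)$ and
\[
\cN=\|W\|_{L^\infty H^2}+\|\sigma\|_{L^2H^2}+\|w\|_{L^2H^3}+\|\p_sW\|_{L^\infty L^2}+\|\p_sW\|_{L^2H^1},\qquad\cR=\de^{J-3}+\cN^{3/2}.
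\]
The quantity $\cN$ is continuous in $S$ and vanishes at $S=0$. We write $X\preceq\cR$ if $X\le C_J\de^{-n}\cR$ with an exponent $n$ independent of $J$. Assume that $\cN\le\de$. We shall prove that $\cN\preceq\cR$.

The remainder solves \eqref{lin} with $F_1=-\div(\sigma w)-R_1^a$ and
\begin{align*}
F_2={}&-w\cdot\na w-\na\big(h(\rho)-h(\rho^a)-h'(\rho^a)\sigma\big)-\frac{\de^2\sigma}{\rho\rho^a}Lw+\frac{\de^2\sigma^2}{\rho(\rho^a)^2}Lv^a-R^a_2 .
\end{align*}
The space $H^2$ is an algebra and acts by multiplication on $H^1$ and on $H^{-1}$. Also, the product of a function in $H^1$ and a function in $L^2$ lies in $H^{-1}$. These facts and \eqref{error} give
\[
\|F\|_{L^2H^1}+\|\p_sF_1\|_{L^2L^2}+\|\p_sF_2\|_{L^2H^{-1}}\preceq\cR .
\]

\textit{First derivatives.} Proposition \ref{prop-lin} gives
\begin{equation}\label{N1}
\|W\|_{L^2H^1}+\|\p_sW\|_{L^2L^2}+\|w\|_{L^2H^2}\preceq\cR .
\end{equation}

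\textit{The time derivative.} The function $\p_sW$ solves \eqref{lin} and vanishes at $s=0$. Its source is $\p_sF$ plus the terms in which $\p_s$ falls on a coefficient, and these are controlled in $L^2L^2$ by \eqref{N1}. The term $\|\p_sW\|_{L^2L^2}$ on the right of \eqref{energy} is also controlled by \eqref{N1}. Lemma \ref{lem-energy} therefore gives
\begin{equation}\label{N2}
\|\p_sW\|_{L^\infty L^2}+\|\p_sw\|_{L^2H^1}\preceq\cR .
\end{equation}

\textit{The highest space derivatives.} To avoid a loss of derivatives, we add $\de^2w\cdot\na\sigma$ to both sides of \eqref{relax}. The transport field becomes $v$, and $G_1$ becomes
\[
\widetilde G_1=-\sigma\div v-\div((\rho^a-1)w)-R_1^a .
\]
In the linear terms of $\widetilde G_1$ and $G_2$, the derivatives not covered by \eqref{N1} have coefficients of size $O(\de)$. Using also \eqref{N2} and the ellipticity of $L$ in \eqref{const}, we find an exponent $n$ such that
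\begin{align*}
\|G_2\|_{L^2H^1}&\lesssim\de\|\sigma\|_{L^2H^2}+\de^{-n}\cR,\\
\de^2\|w\|_{L^2H^3}&\lesssim\|\sigma\|_{L^2H^2}+\de^{-n}\cR,\\
\|\widetilde G_1\|_{L^2H^2}&\lesssim\de\big(\|\sigma\|_{L^2H^2}+\|w\|_{L^2H^3}\big)+\de^{-n}\cR .
\end{align*}
The right-hand side of the damped transport equation is thus bounded in $L^2H^2$ by $C\de\|\sigma\|_{L^2H^2}+C\de^{-n}\cR$.

We apply Lemma \ref{lem-relax} with $k=2$. After integration in time, its transport term is at most $C\de\|\sigma\|_{L^2H^2}^2+C\cN^3$. We obtain
\[
\|\sigma\|_{L^\infty H^2}+\|\sigma\|_{L^2H^2}+\|w\|_{L^2H^3}\preceq\cR .
\]
The continuity equation then bounds $\|\p_s\sigma\|_{L^2H^1}$. Finally, $\|w\|_{L^\infty H^2}^2\lesssim\|w\|_{L^2H^3}\|\p_sw\|_{L^2H^1}$, since $w(0)=0$.

We have shown that there is an absolute exponent $n_0$ such that
\[
\cN\le C_J\,\de^{-n_0}\big(\de^{J-3}+\cN^{3/2}\big)\qquad\text{whenever }\cN\le\de .
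\]
Take $J\ge3n_0+6$. For small $\de$, continuity in $S$ gives $\cN\le2C_J\de^{J-3-n_0}$ as long as the solution exists in $[0,T/\de^2]$. By Theorem \ref{thm-local}, it exists on that whole interval. This proves \eqref{remainder} with $n_1=n_0+3$.

Since $H^2\subset L^\infty$ and $J-n_1\geq3$, we have, uniformly on $[0,T]\times\Omega$,
\[
u^\ep=\de^{-1}(v_1+\chi a_1)+v_2+\chi(a_2+b_2N)+O(\de).
\]
The average of a profile over $(t-2\pi\ep,t)$ differs from its mean in $\theta$ by $O(\ep)$. The average of $u^\ep$ is therefore $U+\chi\av{a_2}+O(\de)$, which gives \eqref{conv}. The convergence in distributions follows by integrating by parts in time in the oscillating terms. \qed

\section{Remarks on the hypotheses}

We do not claim that the constant in \eqref{Re} is optimal. Some bound is to be expected, since the flat Stokes layer is found numerically to be linearly unstable at large Reynolds numbers \cite{BlB}.

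In case (R) the frequency is dictated by the domain, so \eqref{NR} is a condition on its shape. We have not studied whether that condition is generic. Multiple eigenvalues, heat conduction and data which do not start from rest are not covered here.

\appendix
\section{A damped transport equation}

The following lemma is a form of the estimate of Matsumura and Nishida \cite{MN}, which treats tangential derivatives first and then uses the normal component of the momentum equation. A version on the strip is used in \cite{MSWZ}.

\begin{lem}\label{lem-relax}
Let $k\in\{1,2\}$. There is a Hilbert norm $|\cdot|_k$, equivalent to that of $H^k(\Omega)$, with the following property. Let $\gamma\ge0$, $v\in L^2_{\rm loc}(H^3\cap H^1_0)$ and $\Psi\in L^2_{\rm loc}H^k$. Let $\sigma$ be continuous with values in $H^k$ and solve
\[
\de^2(\p_s+\gamma+v\cdot\na)\sigma+\cA\sigma=\Psi .
\]
Then, with constants $c,C>0$ depending only on $\Omega$, $\mu$ and $\mu'$,
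\[
\de^2\frac{d}{ds}|\sigma|_k^2+c\|\sigma\|_{H^k}^2\le C\Big(\|\Psi\|_{H^k}^2+\|\sigma\|_{L^2}^2+\de^2\big(\|v\|_{W^{1,\infty}}+\|v\|_{W^{2,3}}\big)\|\sigma\|_{H^k}^2\Big).
\]
\end{lem}

\begin{proof}
Let $n=\chi N$, $X=n\cdot\na$ and $Z_i=\p_i-n_iX$. The fields $Z_i$ are tangent to $\Gamma$, and together with $X$ they span all derivatives. Put $\Xi=L^{-1}\na\sigma$, so that $\cA\sigma=\div\Xi$ and $\|\Xi\|_{H^{j+1}}\lesssim\|\sigma\|_{H^j}$. We need three facts, in which $j\in\{0,1\}$.

First, Ne\v cas' inequality gives
\begin{equation}\label{A1}
\int_\Omega\sigma\,\cA\sigma=-\int_\Omega\Xi\cdot L\Xi\ge c\|\na\sigma\|_{H^{-1}}^2\ge c\|\sigma\|_{L^2}^2-C\Big|\int_\Omega\sigma\Big|^2 .
\end{equation}

Second, $Z_i\Xi$ vanishes on $\Gamma$, and $LZ_i\Xi-\na Z_i\sigma=[L,Z_i]\Xi+[Z_i,\na]\sigma$ is bounded in $H^{j-1}$ by $C\|\sigma\|_{H^j}$. Hence
\begin{equation}\label{A2}
\|[Z_i,\cA]\sigma\|_{H^j}\lesssim\|\sigma\|_{H^j},\qquad\|Z_i\Xi\|_{H^{j+1}}\lesssim\|Z_i\sigma\|_{H^j}+\|\sigma\|_{H^j}.
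\end{equation}

Third, $L=\nu\na\div-\mu\curl\curl$, so $\nu X\cA\sigma-X\sigma=\mu\,n\cdot\curl\curl\Xi$. Since $n\times n=0$, the operator $n\cdot\curl$ contains only the fields $Z_i$. Thus \eqref{A2} gives
\begin{equation}\label{A3}
\|\nu X\cA\sigma-X\sigma\|_{H^j}\lesssim\sum_i\|Z_i\sigma\|_{H^j}+\|\sigma\|_{H^j}.
\end{equation}

For $0\le l\le k$, let
\[
\mathfrak q_l(\sigma,\sigma')=\sum_{I}\int_\Omega X^lZ^I\sigma\;X^lZ^I\sigma'\,dx,
\]
where $Z^I$ runs over the products of $k-l$ of the fields $Z_i$. When $l=0$, an integration by parts gives $|\int_\Omega Z^I\sigma|\lesssim\|\sigma\|_{H^{k-1}}$. We use \eqref{A1} and \eqref{A2} for $l=0$, and \eqref{A2} and \eqref{A3} for $l\ge1$. In every case,
\[
\mathfrak q_l(\cA\sigma,\sigma)\ge c\,\mathfrak q_l(\sigma,\sigma)-C\sum_{l'<l}\mathfrak q_{l'}(\sigma,\sigma)-C\|\sigma\|_{H^{k-1}}^2 .
\]
For $M$ large, define $(\sigma,\sigma')_k=\int_\Omega\sigma\sigma'+\sum_lM^{-l}\mathfrak q_l(\sigma,\sigma')$. We interpolate $H^{k-1}$ between $L^2$ and $H^k$. This shows that the associated norm $|\cdot|_k$ is equivalent to that of $H^k$, and that
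\[
(\cA\sigma,\sigma)_k\ge c\|\sigma\|_{H^k}^2-C\|\sigma\|_{L^2}^2 .
\]

Finally, we apply each operator $X^lZ^I$ to the equation. By the embedding $H^1\subset L^6$, its commutator with $v\cdot\na$ is bounded from $H^k$ to $L^2$ by $C(\|v\|_{W^{1,\infty}}+\|v\|_{W^{2,3}})$. The $L^2$ identity for a transport equation with a Lipschitz field vanishing on $\Gamma$, followed by Young's inequality, gives the result.
\end{proof}

\end{document}
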